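\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Pol}{\mathcal P}

\title[Virtual Anosov flows]{Virtual Anosov flows on hyperbolic 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed hyperbolic $3$--manifold is shown to have a finite cover that carries a contact Anosov flow. This answers a question of Potrie. The cover is glued from blocks that are foliated by closed $1$--forms, in such a way that the Euler classes cancel. An intermediate result is a one-parameter version of the virtual fibering theorem: some finite cover has a plane of cohomology classes in which all but finitely many rays are fibered.
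\end{abstract}

\maketitle

\section{Introduction}

By the virtual fibering theorem \cite{Agol08,Agol13}, every closed hyperbolic $3$--manifold has a finite cover with a pseudo-Anosov flow. Those flows always have singular orbits. Potrie asked whether one can do without them \cite[Question 8]{Potrie}.

\begin{question}[Potrie]\label{question}
Does every closed hyperbolic $3$--manifold have a finite cover that carries an Anosov flow?
\end{question}

The first Anosov flows on hyperbolic $3$--manifolds are due to Goodman \cite{Goodman}, and contact examples are due to Foulon and Hasselblatt \cite{FH}. B\'eguin, Bonatti, Ma and Yu recently constructed large families of fibered examples \cite{BBMY}. These constructions use surgery, so they produce the manifold together with the flow, and its commensurability class cannot be prescribed. The question is listed as open by Barthelm\'e, Salmoiraghi and Tsang \cite[Question 7.5]{BST}. We answer it affirmatively.

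\begin{theorem}\label{main}
Every closed hyperbolic $3$--manifold has a finite cover that admits a smooth contact form whose Reeb flow is Anosov.
\end{theorem}

Known properties of such flows \cite{Barbot,Thurston,Mitsumatsu} give the following.

\begin{corollary}
Every closed hyperbolic $3$--manifold has a finite cover $\tilde M$ such that $\tilde M$ carries a skew $\R$--covered Anosov flow, $\pi_1(\tilde M)$ is an extended convergence group, and $\tilde M\times[-1,1]$ is a Liouville domain.
\end{corollary}

The weak stable foliation of an Anosov flow is taut, and its Euler class vanishes when it is orientable. So Question \ref{question} includes a problem of realizing an Euler class in a finite cover. Problems of this kind were raised by Yazdi \cite{Yazdi} for classes of dual Thurston norm one. Liu \cite{Liu} solved some of them by stacking differently foliated blocks in a cyclic cover, which he calls a \emph{medley}, and by controlling the Euler class with a nonvanishing Alexander polynomial. We take both ideas from his paper. Our blocks have many boundary components, and they are glued along a graph.

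The foliations on our blocks come from a loop of cohomology classes that is fibered at all but finitely many points. Such a loop is provided by the next theorem. Guts are recalled in Section \ref{Sec-guts}.

\begin{theorem}\label{main_plane}
Every closed hyperbolic $3$--manifold has an oriented finite cover $M$ with linearly independent classes $\phi,\sigma\in H^1(M;\Q)$ such that $\sigma$ is fibered, and $\phi+s\sigma$ is fibered for all but finitely many $s\in\R$. Each exceptional $s$ is rational, and the guts of $\phi+s\sigma$ are then solid tori on which $\sigma$ is nonzero.
\end{theorem}

\subsection*{Ingredients}
Suppose that a closed $3$--manifold is almost foliated by negatively curved surfaces, and that a unit vector field tangent to these surfaces spins very fast in the transverse direction. Then the manifold looks locally like the unit tangent bundle of a negatively curved surface, and it has an Anosov flow. A fibration never admits such a vector field, because its Euler class is nonzero. We therefore let the fibration vary slowly across a large cover, from a fibered class to its negative, and arrange for the Euler classes to cancel exactly.

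The spinning vector field is recorded by a flat connection. We cut along surfaces on which all relevant Euler classes vanish, and a nonvanishing Alexander polynomial gives flat connections between the cuts. The malnormal special quotient theorem provides blocks that redistribute holonomy among their boundary components. A construction with Kahn--Markovic surfaces provides blocks that pass holonomy across the exceptional classes of Theorem \ref{main_plane}. Matching the boundaries is then a finite linear problem. Solving linear gluing equations and matching pieces in further covers is an idea familiar from \cite{Agol13}. The proof of Theorem \ref{main_plane} follows the scheme of \cite{Agol08}, with a new termination argument.

\subsection*{Organization}
Section \ref{Sec-criterion} contains the criterion for an Anosov flow. Sections \ref{Sec-covers} and \ref{Sec-guts} develop tools concerning finite covers and guts. Theorem \ref{main_plane} is proved in Section \ref{Sec-plane}. The cutting surfaces are found in Section \ref{Sec-Alexander}, and the blocks are built in Section \ref{Sec-blocks}. Theorem \ref{main} is proved in Section \ref{Sec-proof}.

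Throughout, manifolds are oriented, and (co)homology has rational coefficients unless stated otherwise. Finite covers may be disconnected. An \emph{elevation} of a map to a cover is a component of its pullback. Classes and forms keep their names when pulled back.

\section{A criterion for Anosov flows}\label{Sec-criterion}

A \emph{good pair} $(u,g)$ on a $3$--manifold consists of a nonsingular closed $1$--form and a Riemannian metric for which the leaves of $\ker u$ have negative Gauss curvature. Connections on oriented plane bundles are $SO(2)$--connections, and $J$ denotes rotation by a right angle. For a connection $D$ and a real $1$--form $\theta$, we abbreviate $D-2\pi\theta J$ to $D-\theta$.

\begin{proposition}\label{criterion}
For an unbounded set of integers $n>0$, let $(M_n,g_n)$ be a closed Riemannian $3$--manifold with a nonsingular $1$--form $u_n$. Suppose that $M_n$ is covered by charts in which $(u_n,g_n)$ approaches, uniformly in $C^\infty$, a fixed compact family of good pairs. Let $\nabla_n$ be the connection on $\ker u_n$ obtained by projecting the Levi-Civita connection. Suppose that $\ker u_n$ has a flat connection $D_n$ with $\nabla_n=D_n+a_nJ$, where $a_n-2\pi nu_n$ is uniformly bounded in $C^\infty$.

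Then, for large $n$, some finite cover of $M_n$ has a contact form with Anosov Reeb flow.
\end{proposition}

\begin{proof}
We drop the index $n$. Transport $D$ to $\ker a$ by the shortest rotation, which tends to the identity in $C^\infty$. The connection that $g$ induces on $\ker a$ is then $D+(a+b)J$, where $b\to0$ in $C^\infty$. Change $D$ and $b$ by a small closed form so that $D$ has finite holonomy. In a finite cover, $\ker a$ then has a $D$--parallel oriented orthonormal frame $X,Y$. Let $T$ be normal to $\ker a$ with $a(T)=1$, so that $T\to0$ in $C^\infty$. Let $(\alpha,\beta,a)$ be the coframe dual to $(X,Y,T)$. The structure equations read
$$d\alpha=a\wedge\beta+\varepsilon_1,\qquad d\beta=-a\wedge\alpha+\varepsilon_2,\qquad da=\kappa\,\alpha\wedge\beta+\varepsilon_3,$$
with $\kappa=da(X,Y)$. Since $da$ is the curvature form of $\nabla$, it is bounded in $C^\infty$, and $\kappa$ approaches minus the Gauss curvature. So $\kappa$ lies between two positive constants.

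Each coefficient of $\varepsilon_i$ in our coframe is the value, on $X$ and $Y$, of a tensor that tends to zero in $C^\infty$, because that tensor contains a factor $b$, $T$ or $|T|$. The covariant derivatives of $X$ and $Y$ along $X,Y,T$ are bounded. Hence these coefficients tend to zero, together with their derivatives along $X,Y,T$.

It follows that $\alpha$ is a contact form. Its Reeb field is $R=X+yY+zT$, where $y$, $z$ and their derivatives along the frame tend to zero. The forms $\beta'=\beta-y\alpha$ and $a'=a-z\alpha$ annihilate $R$, and up to errors that tend to zero in the coframe,
$$\mathcal L_Ra'=\kappa\beta',\qquad \mathcal L_R\beta'=a'.$$
Thus the nondegenerate quadratic form $a'\beta'$ on $TM/\R R$ has positive definite Lie derivative. By the quadratic form criterion of Lewowicz (see \cite{Wojtkowski}), $R$ is Anosov.
\end{proof}

This is the usual computation for geodesic flows; compare \cite{Mitsumatsu}.

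\section{Finite covers}\label{Sec-covers}

Let $M$ be a closed hyperbolic $3$--manifold with fundamental group $\Gamma$. We write $\Lambda(H)$ and $\Omega(H)$ for the limit set and the domain of discontinuity of a subgroup $H$. We use the following facts; see \cite{AFW} for the first two.

\begin{enumerate}
\item[(F1)] The group $\Gamma$ is virtually compact special \cite{Agol13,Wise}. In a hyperbolic, virtually compact special group, quasiconvex subgroups are virtually compact special, separable, and virtual retracts.
\item[(F2)] A finitely generated subgroup of $\Gamma$ is quasiconvex unless it is a virtual fiber. In particular, it is quasiconvex if its domain of discontinuity is nonempty.
\item[(F3)] Any two disjoint closed round disks in the sphere at infinity are separated by the limit circle of a quasi-Fuchsian closed surface subgroup \cite{KM}.
\item[(F4)] (Ping-pong.) Join finitely many compact spaces in $M$, with quasiconvex fundamental groups, by geodesic segments. Suppose that at each space the segments start along fixed rays, which end in distinct orbits of its domain of discontinuity. If the segments are long enough, the resulting graph of spaces is $\pi_1$--injective with quasiconvex group, and given compact sets in the covers for the vertex groups embed disjointly in the cover for this group. The analogous statement holds in any torsion-free hyperbolic group. See \cite{Gitik,BC}.
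\end{enumerate}

Given a finite cover $X'\to X$ and a double cover $X''\to X'$, we define the \emph{choice cover} $\hat X\to X$. A point over $x\in X$ is a choice of one point of $X''$ above each point of $X'$ above $x$. A cochain or form $\beta$ on $X''$ gives one on $\hat X$, denoted $\hat\beta$, by summing over the chosen sheets. This operation commutes with the differential.

Suppose that a map $K\to X$ has a preferred lift to $X'$, which has two lifts $K_0,K_1$ to $X''$. Then the pullback of $K$ to $\hat X$ splits into two parts $K^+,K^-$ of equal degree, according to which of $K_0,K_1$ is chosen. If $\beta$ is anti-invariant, the average of $\hat\beta$ over the sheets of $K^\pm\to K$ is $\pm\beta|_{K_0}$, since the remaining choices cancel in pairs.

\begin{lemma}\label{signs}
Let $X$ be a connected complex whose fundamental group is a quasiconvex subgroup of $\Gamma$. Let $P_0,\dots,P_r\to X$ be $\pi_1$--injective maps whose groups form a malnormal collection of quasiconvex subgroups. For every $\tau\in H^1(P_0)$, some finite cover of $X$ has a class that restricts to $\tau$ or $-\tau$ on each elevation of $P_0$, and to zero on each elevation of $P_1,\dots,P_r$. Each sign accounts for half of the degree.
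\end{lemma}

\begin{proof}
The last assertion can always be achieved by adding a second copy of the cover with the opposite class. Assume $\tau\neq0$. By the malnormal special quotient theorem, in the form \cite[Corollary 2.8]{AGM}, there are arbitrarily deep finite-index normal subgroups $\dot P_i$ of $\pi_1P_i$ such that killing $\dot P_0\cap\ker\tau$ and $\dot P_1,\dots,\dot P_r$ gives a hyperbolic, virtually compact special group. The virtually cyclic quotient of $\pi_1P_0$ embeds in it as an almost malnormal subgroup \cite{Osin}.

Pass to a finite-index subgroup of the quotient that is the fundamental group of a compact special cube complex $C$. The elevations of $P_1,\dots,P_r$ become trivial. Those of $P_0$ become pairwise nonconjugate maximal cyclic subgroups, through which $\tau$ factors. Represent them by closed combinatorial geodesics, and call these loops and their elevations \emph{marked}. Fix a marked loop $z$. It suffices to find a class on a finite cover that is, up to sign, the pullback of a fixed generator of $H^1(z)$ on each elevation of $z$, and is zero on the other marked loops. Indeed, we can then rescale these classes and add them in a fiber product.

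Let $\Sigma$ be a hyperplane crossed by $z$, and let $\Sigma_1$ be an elevation to a deep regular cover $C_1$. At each point where a marked loop of $C_1$ crosses $\Sigma_1$, attach a separate copy of that loop. Call the result $K$. In the universal cover a combinatorial geodesic crosses a hyperplane at most once, so no attached loop has a power in $\pi_1\Sigma_1$. By (F4), applied to $\Sigma$ and high powers of the loops that cross it, $K$ is $\pi_1$--injective with quasiconvex group.

Select an attached loop $z_1$ lying over $z$. Let $\chi\colon\pi_1K\to\{\pm1\}$ be trivial on $\Sigma_1$ and $z_1$, and nontrivial on every other attached loop. By (F1), $\chi$ extends to a finite cover $C'$ of $C_1$, and defines a double cover $C''$. Let $\beta$ be dual to the difference of the two lifts of $\Sigma_1$ to $C''$. It takes the values $\pm1$ on the two lifts of $z_1$. Any other marked loop of $C'$ either misses $\Sigma_1$ or has connected preimage, so $\beta$ vanishes on its elevations. On the choice cover of $C_1$, the class $\hat\beta$ therefore has the desired values over $z_1$ and vanishes over all other marked loops. Repeat this for each elevation of $z$ to $C_1$, and add.
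\end{proof}

Our next aim is to amalgamate a quasiconvex subgroup with a surface group along a prescribed curve, without passing to a finite-index subgroup of the former. We use a version of the Maskit combination theorem; compare \cite{Gitik,BC}.

\begin{lemma}\label{combination}
Let $H,Q$ be quasiconvex subgroups of infinite index, and $D=H\cap Q$. Let $B\subset\Omega(H)$ be an open set that contains $\Lambda(Q)\setminus\Lambda(D)$ and is precisely invariant under $D$ in $H$. Suppose that $R=\Omega(H)\setminus HB$ is nonempty. Then $Q$ has a finite-index subgroup $Q'\supset D$ such that $\langle H,Q'\rangle=H*_DQ'$, and every element of this group outside $H$ moves $R$ off itself.
\end{lemma}

\begin{proof}
The set $C=\Omega(D)\setminus B$ is $D$--cocompact and lies in $\Omega(Q)$. So $qC$ meets $C$ for only finitely many double cosets $DqD$ in $Q$. By separability, choose $Q'$ to avoid the nontrivial ones. Then $qC\subset B$ for $q\in Q'\setminus D$, while $hB\subset C$ for $h\in H\setminus D$. Hence a reduced word with a letter in $Q'\setminus D$ maps $R$ into $HB$.
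\end{proof}

\begin{lemma}\label{necklace}
Let $H$ be a quasiconvex subgroup of infinite index. Let $c$ be a simple closed curve on $\Omega(H)/H$ that is nontrivial in $H$. Then $\Gamma$ has a quasiconvex subgroup $H*_{\langle c\rangle}\pi_1\Sigma$, where $\Sigma$ is a closed surface on which $c$ is a nonseparating simple curve.
\end{lemma}

\begin{proof}
Lift an open annular neighborhood of $c$ to a $c$--invariant strip $A\subset\Omega(H)$, and put $U=\Omega(\langle c\rangle)\setminus A$. Call a finitely generated group containing $c$ \emph{confined} if $U$ lies in its domain of discontinuity and is precisely invariant under $\langle c\rangle$. Confined groups are quasiconvex.

Choose a cyclic chain of an even number of small round disks that goes once around the annulus. We require consecutive boundary circles to cross, and other pairs of disks to be disjoint. Lift each disk to $A$. By (F3), choose in each lift a surface group whose limit circle is close to the boundary. These limit circles and their $c$--translates have connected union. Apply Lemma \ref{combination} repeatedly with $D=1$, starting from $\langle c\rangle$. We get a confined group $G_0$ containing finite-index subgroups of the even-numbered surface groups, and a confined group $G_1$ for the odd-numbered ones.

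Let $D=G_0\cap G_1$, so that $\Lambda(D)=\Lambda(G_0)\cap\Lambda(G_1)$. The images of $U$ and of $\Lambda(G_1)\setminus\Lambda(D)$ in $\Omega(G_0)/D$ are disjoint compact sets. After replacing $G_0$ by a finite-index subgroup containing $D$, disjoint compact neighborhoods of them embed disjointly in $\Omega(G_0)/G_0$. Lemma \ref{combination} now gives a confined group whose limit set contains all the circles.

The component of this limit set that contains the circles is $c$--invariant. It is therefore the limit set of a one-ended free factor $G$ containing $c$. Let $Q$ be the stabilizer in $G$ of the component of $\Omega(G)$ that contains the connected set $U$. This component is a disk, so $Q$ is a closed surface group containing $c$. Since $\Lambda(Q)\subset A\cup\Lambda(\langle c\rangle)$, we have $Q\cap H=\langle c\rangle$. Apply Lemma \ref{combination} with $B=A$. Finally, by (F1), pass to a finite cover of the surface to which $c$ lifts as a nonseparating simple curve.
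\end{proof}

\begin{lemma}\label{halving}
Let $H$ and $c$ be as in Lemma \ref{necklace}, and let $K\to M$ be an aspherical complex with fundamental group $H$. There are a finite cover $\hat M$ and a partition of the pullback of $K$ into parts $K^+,K^-$ of equal degree, with the following properties.
\begin{enumerate}
\item The preimages of $c$ in $K^+$ and in $K^-$ are homologous in $\hat M$.
\item For each $\theta\in H^1(K)$ with $\theta(c)=0$, some class in $H^1(\hat M)$ has average $\pm\theta$ on $K^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite cover $M'$ whose group retracts onto $H*_{\langle c\rangle}\pi_1\Sigma$. Consider the character that is trivial on $H$ and is the mod $2$ intersection number with $c$ on $\Sigma$. It defines a double cover $M''\to M'$, and we let $\hat M$ be the choice cover. The two lifts of $c$ are homologous in the double cover of $\Sigma$. So a $2$--form dual to their difference is exact, and applying $\beta\mapsto\hat\beta$ gives (1). A class $\theta$ as in (2) extends by zero over $\pi_1\Sigma$ as a twisted cocycle. The retraction turns it into an anti-invariant class on $M''$, and (2) follows.
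\end{proof}

\section{Guts and polytopes}\label{Sec-guts}

We use the terminology of \cite{Gabai83,AZ}. A \emph{guts piece} is a connected taut sutured manifold with nonempty boundary that is reduced, horizontally prime, and not a product. Ours always come with a $\pi_1$--injective map to a closed hyperbolic $3$--manifold. A guts piece is either a solid torus, or it has no essential annulus with boundary in $R_+\cup R_-$, since surgery on a non-product annulus gives a horizontal surface \cite[Section 3]{AZ}. In the second case we call it \emph{acylindrical}.

Let $G$ be a taut sutured manifold or a closed hyperbolic manifold, and let $\phi\in H^1(G)$. If $\phi\neq0$, there is a taut decomposition along a surface dual to a positive multiple of $\phi$ \cite[Lemma 0.7]{Gabai87}. Decompose further along horizontal surfaces, product annuli and product disks, and discard the products. We call the resulting guts pieces \emph{guts of $G$ along $\phi$}, or guts of $\phi$ when $G$ is closed. The choices involved will not matter. A guts piece is its own guts along $0$. Gabai's complexity takes values in a well-ordered set. It strictly decreases when a guts piece is replaced by a piece of its guts along a nonzero class; see \cite[Section 4]{Gabai83} and \cite[Section 2]{AZ}.

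For a polytope $\Pol$ and a linear function $\phi$, let $\Pol_\phi$ be the face on which $\phi$ is minimal. We say that $\phi$ \emph{selects} this face, and write $\Pol_{\phi,\phi'}$ for $(\Pol_\phi)_{\phi'}$. Polytopes are considered up to translation, and sums are Minkowski sums.

\begin{theorem}\label{polytopes}
Each connected $G$ as above, and each finite-volume hyperbolic $3$--manifold $G$, has an integral polytope $\Pol(G)\subset H_1(G;\R)$, natural under homeomorphisms, with the following properties.
\begin{enumerate}
\item For a finite-volume hyperbolic manifold it is half the dual Thurston norm ball. For a product it is a point, and for any other taut solid torus it is a segment. Exchanging $R_+$ and $R_-$ replaces $\Pol(G)$ by $-\Pol(G)$.
\item A connected cover $G'\to G$ of degree $d$ maps $\Pol(G')$ onto $d\,\Pol(G)$.
\item For a taut decomposition along a surface dual to $\phi$, the images of the polytopes of the components sum to $\Pol(G)_\phi$. For a decomposition along horizontal surfaces, product annuli or product disks, they sum to $\Pol(G)$.
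\end{enumerate}
\end{theorem}

With a suitable sign convention, this is the polytope of the universal $L^2$--torsion of Friedl and L\"uck \cite{FL}. It is defined for taut sutured manifolds by Herrmann's theorem \cite{Herrmann}. It is a single polytope, not just a formal difference, by Kielak's theorem on determinants of square matrices \cite{Kielak}. For the properties, see \cite{FL} and Duan \cite{Duan}, in particular \cite[Theorem 1.3]{Duan}.

By (2), the pullback of a class selects the preimage of the face that the class selects. So if two classes select equal faces, or intersecting faces, the same holds in all finite covers. Given $G\to M$ and a connected finite cover $M'$ of $M$, let $\Pol(G;M')\subset H_1(M';\R)$ be the sum of the images of the polytopes of all elevations of $G$. Taut decompositions lift, so (3) also holds for these sums.

\begin{lemma}\label{full}
If $G'$ is a connected finite cover of a guts piece $G$, then no nonzero class in $H^1(G';\R)$ is constant on $\Pol(G')$.
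\end{lemma}

\begin{proof}
We may assume that $G$ is acylindrical and that the cover is regular. Then $G'$ is acylindrical. We first show that it is horizontally prime.

A horizontal surface divides $G'$ into a lower and an upper part. Inclusion of lower parts orders the isotopy classes, and chains are finite by Haken finiteness. Use least area representatives for a deck-invariant metric. They realize the order, and they intersect essentially \cite{FHS}. Let $S\wedge T$ and $S\vee T$ be the frontiers of the intersection and of the union of the lower parts, with null-homologous components removed. Euler characteristic is additive under cut-and-paste, so these are again horizontal surfaces. The removed components are tori, and they bound solid tori.

Call the minimal classes above $R_-$ \emph{atoms}, and let $T$ be a minimal upper bound for all atoms. For a deck transformation $g$, the class $T\wedge gT$ is also an upper bound, so $gT=T$. Thus $T$ has an invariant representative. It descends to $G$, and hence $T=R_+$. Suppose that $R_+$ is not an atom. Take a maximal $S<R_+$, and an atom $A\not\leq S$. Then $A\wedge S=R_-$ and $A\vee S=R_+$. The region between these two surfaces is a copy of $G'$. Incompressible annuli cut it into solid tori, regions below $A$ and above $S$, and regions below $S$ and above $A$. By acylindricity, one of these regions carries $\pi_1G'$. Then $A$ or $S$ is parallel to $R_+$, a contradiction.

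Now double $G'$ along $R_+\cup R_-$. The double is hyperbolic of finite volume, and the guts of the class $\rho=[R_+]$ are $G'$ and its mirror image. A class that is constant on $\Pol(G')$ extends to the double by folding. By Theorem \ref{polytopes}, the extension is constant on the face selected by $\rho$, so it lies in the span of the open Thurston cone containing $\rho$. Agol and Zhang show that this span is the kernel of restriction to the guts \cite[Theorem 1.3]{AZ}. Their hypothesis on the boundary holds because $\rho$ is nonzero on each boundary torus. So the class is zero.
\end{proof}

\begin{lemma}\label{detection}
Let $M$ be closed hyperbolic, $u\in H^1(M)$, and let $\delta$ be a finite set of essential loops. Let $G\to M$ be a guts piece. Suppose that, for every connected finite cover $M'$, the face $\Pol(M')_u$ is a sum of segments parallel to elevations of loops in $\delta$, and has $\Pol(G;M')$ as a summand. Then $G$ is a solid torus, and a power of its core is freely homotopic to a power of a loop in $\delta$.
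\end{lemma}

\begin{proof}
Otherwise some essential loop $z$ in $G$ shares no power with a loop in $\delta$, up to free homotopy. Apply Lemma \ref{signs} to the maximal cyclic subgroups containing these loops. It gives a class on a finite cover that vanishes on all elevations of $\delta$ and on no elevation of $z$. This class is constant on $\Pol(G;M')$, contrary to Lemma \ref{full}.
\end{proof}

\section{A loop of fibrations}\label{Sec-plane}

\begin{proof}[Proof of Theorem \ref{main_plane}]
By \cite{Agol08,Agol13}, there is a finite cover $M_0$ with $b_1(M_0)\geq2$, a fibered class $\sigma$, and an RFRS tower $M_i$. Thus the groups $\Gamma_i=\pi_1M_i$ are nested and normal in $\Gamma_0$, they intersect trivially, and $\Gamma_{i+1}$ contains the kernel of $\Gamma_i\to H_1(M_i;\Q)$. Choose $\phi_i\in H^1(M_i;\R)$ injective on $H_1(M_i;\Q)$. In a rational polytope in $H_1(M_i;\R)$, a class $\phi_i+s\sigma$ selects either a point or a segment on which $\sigma$ is not constant.

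\emph{A forest.} A \emph{node of level $i$} is a guts piece $R\to M_0$ with an elevation $R'\to M_i$ such that
\begin{enumerate}
\item[(a)] $\pi_1R'$ contains the kernel of $\sigma$ on $\pi_1R$;
\item[(b)] every class in $H^1(M_i)$ restricts on $R'$ to a multiple of $\sigma$.
\end{enumerate}
For each face of $\Pol(M_0)$ selected by some $\phi_0+s\sigma$, choose a rational class that selects it. The guts pieces of these classes are the roots of our forest. They satisfy (b) by Lemma \ref{full}.

We define the children of a node $(R,R')$ of level $i$. Let $R''$ be an elevation of $R'$ to $M_{i+1}$. By (b) and the RFRS property, $R''$ also satisfies (a), so $R''\to R$ is a cyclic cover dual to $\sigma$. For each face of $\Pol(R'')$ selected by some $\phi_{i+1}+s\sigma$, choose a rational class on $R''$ that selects it. Whenever possible, choose a class pulled back from $R$. In that case the children are the pairs $(S,S')$, where $S$ is a piece of the guts of $R$ along this class and $S'$ is an elevation of $S$ to $R''$. Otherwise the children are the pairs $(S,S)$, where $S$ is a piece of the guts of $R''$ along the chosen class. The children satisfy (a), and they satisfy (b) by Lemma \ref{full}. Each node has finitely many children.

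By induction, for any classes $\theta_i=\phi_i+s_i\sigma$ there is a list of nodes of level $j$ such that
\begin{equation}\label{model}
\Pol(M')_{\theta_0,\dots,\theta_j}=\sum\Pol(R';M')
\end{equation}
for every connected finite cover $M'$ of $M_j$. The same holds with $\Pol(M')$ replaced by the polytope of any node, and the forest by its tree of descendants.

\emph{Termination.} We claim that along any infinite branch, $R$ is eventually a solid torus on which $\sigma\neq0$. It suffices to show that the chosen classes are eventually pulled back from $R$. Indeed, Gabai's complexity then makes $R$ eventually constant. By (a), the kernel of $\sigma$ on $\pi_1R$ lies in every $\Gamma_i$, so it is trivial.

If $\sigma$ vanishes on $R$, then $R''=R$ and every class is pulled back. By what we just said, such a node lies on no infinite branch. So it has only finitely many descendants.

Consider an infinite branch $(R_i,R_i')$, obtained from elevations $R_i''$ and classes $\theta_{i+1}$. Let $w_i$ be the width of $\Pol(R_i')$ with respect to the primitive integral class on $R_i'$ proportional to $\sigma$. It is a positive integer by Lemma \ref{full}. In a cyclic cover dual to $\sigma$, both the $\sigma$--width and the divisibility of $\sigma$ are multiplied by the degree. So $R_i''$ gives the same number $w_i$. Passing to $R_{i+1}'$ cannot increase the $\sigma$--width or decrease the divisibility. Hence $w_{i+1}\leq w_i$, and equality holds for all $i\geq i_0$, say.

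For such $i$, the face $\Pol(R_i'')_{\theta_{i+1}}$ has full $\sigma$--width, so it meets both faces $\Pol(R_i'')_{\pm\sigma}$. Selection by $\theta_{i+1}$ therefore commutes with selection by $\pm\sigma$, in all covers. It follows that $\Pol(R_j';M')_{\pm\sigma}$ is a summand of
$$\Pol(R_{i_0}';M')_{\pm\sigma,\theta_{i_0+1},\dots,\theta_j}.$$
The guts pieces of $R_{i_0}'$ along $\pm\sigma$ can be regarded as nodes on which $\sigma$ vanishes. Their descendants die out, so the displayed polytope is a point for all large $j$.

For such $j$, let $\bar\Pol$ be the image of $\Pol(R_j'')$ in $H_1(M_{j+1};\R)$. Then $\sigma$ has a unique maximum and a unique minimum on $\bar\Pol$, and $\theta_{j+1}$ selects the segment between them. The group $\pi_1R_j$ acts on $M_{j+1}$ by deck transformations. It preserves $\bar\Pol$ and $\sigma$, and hence this segment. Average a rational class that selects the segment over this action. The average still selects the segment, and its restriction to $R_j''$ is pulled back from $R_j$. This proves the claim.

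\emph{Conclusion.} The children of a solid torus with $\sigma\neq0$ are of the same kind. By K\"onig's lemma, there is a level $j$ at which all nodes are of this kind. Put $M=M_j$, and let $\delta$ be the set of their cores. Take $\phi=\sum_{i\leq j}\epsilon^i\phi_i$ with $\epsilon>0$ small. Each $\phi+s\sigma$ selects the same face of $\Pol(M)$ as some sequence $\theta_0,\dots,\theta_j$. This is because the finitely many values of $s$ at which the face can change are polynomials in $\epsilon$, and they are ordered lexicographically by their coefficients. By \eqref{model}, the selected faces in all covers are sums of segments parallel to elevations of $\delta$. This property passes to subfaces and holds for $\pm\sigma$, so it survives a small perturbation that makes $\phi$ rational.

By Lemma \ref{detection}, the guts of each rational class $\phi+s\sigma$ are solid tori with $\sigma\neq0$. If they are nonempty, then $\sigma$ is not constant on the selected face. That happens for only finitely many $s$, all rational. The intervals between these values lie in open Thurston cones that contain fibered classes.
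\end{proof}

From now on, $M$, $\phi$ and $\sigma$ are as in Theorem \ref{main_plane}. Let $\mathcal C$ be the boundary of the parallelogram with vertices $\pm\phi\pm s_0\sigma$, for a large integer $s_0$. Its nonfibered points are called \emph{walls}. There are $r\geq1$ walls on $\phi+\R\sigma$, and the others are their negatives. We always make our choices for the former, and treat the latter by changing all signs.

\begin{lemma}\label{wall}
Let $u$ be a wall on $\phi+\R\sigma$. There are a link $L$, a closed form $\omega$ in the class $u$ that is nonsingular off $L$, and a closed form representing $\sigma$, such that near each component of $L$
$$\omega=d\,\mathrm{Re}(z^p),\qquad \sigma=dy,$$
in local coordinates $(z,y)\in\C\times\R$, with $p\geq2$.

Moreover, for every $B>0$ and every small neighborhood $U$ of $L$, there is a metric $g$ on $M$ with the following property. Let $\theta$ be a sufficiently $C^2$--small closed form on a $3$--manifold immersed in $M$. If $\theta=f(y)dy$ over $U$, with $f\neq0$ and $|f'|\leq B|f|$, then $(\omega+\theta,g)$ is good.
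\end{lemma}

\begin{proof}
A taut sutured solid torus other than a product is the mapping torus of $\{|\mathrm{Re}\,z^p|\leq1,\ |\mathrm{Im}\,z^p|\leq1\}$ under multiplication by a $p$th root of unity, with $p\geq2$. The functions $\mathrm{Re}\,z^p$ on the guts and the projections on the product regions fit together to a map $M\to S^1$, which gives $\omega$. The link $L$ consists of the cores. Since $\sigma$ is nonzero on each core, we can arrange $\sigma=dy$ nearby. Put different cores at different levels. The regular levels are taut and $M$ is hyperbolic, so each component of a singular level cut along its core has negative Euler characteristic.

Near $L$ we use the metric $e^{2\lambda|z|^2}(|dz|^2+dy^2)$. Write $h=\mathrm{Re}\,z^p$ and $W^2=f^2+|\nabla h|^2$. Let $h_{11}=-p(p-1)h/|z|^2$ be the second derivative of $h$ in the unit direction perpendicular to $\nabla h$. For the Euclidean metric, the curvature and the Laplacian of a leaf of $dh+f\,dy$ satisfy
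\begin{align*}
K_0&\leq\frac{-f^2h_{11}^2+h_{11}|\nabla h|^2f'}{W^4}\leq\frac{B^2}{4},\\
\Delta|z|^2&\geq2-\frac{2ph\,|\nabla h|^2(h_{11}+f')}{W^4}\geq2-2B|z|.
\end{align*}
The last step uses $hh_{11}\leq0$ and $p|h|\leq|z||\nabla h|$. The curvature for the conformal metric has the sign of $K_0-\lambda\Delta|z|^2$. So it is negative for $|z|\leq1/(2B)$ if $\lambda>B^2/4$. This also holds for $f\equiv0$, away from $L$.

Extend the germ of this metric so that the singular levels, cut along $L$, are negatively curved. To do so, take hyperbolic metrics with geodesic boundary of the right lengths, and interpolate convex warping functions in the collars. Nearby regular levels are then negatively curved as well. The space of negatively curved metrics on a closed surface is path connected, so we can extend over the remaining levels. Outside a small neighborhood of $L$, being good is an open condition on $\theta$.
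\end{proof}

Choose closed forms $\omega_q$ in the classes $q\in\mathcal C$, depending continuously on $q$, with $\omega_{-q}=-\omega_q$. We require them to be nonsingular off the walls, and to satisfy $\omega_{u+s\sigma}=\omega+s\sigma$ near each wall $u$. Local families can be joined at rational classes, where nonsingular representatives are unique up to isotopy.

The $2r$ components of $\mathcal C$ minus the walls are called \emph{colors}. For each color $k$, fix an oriented plane bundle $E_k$ on $M$ and a continuous family of isomorphisms $I_q\colon E_k\to\ker\omega_q$. We normalize them near each wall as follows. Call the adjacent colors $\pm$, according to the sign of $s$. Let $X_\pm$ be the vector field dual to $\omega$ plus $\pm\rho\,\partial_y$, where $\rho$ is a bump function near $L$ and the dual is taken for a metric that is Euclidean near $L$. We identify $E_\pm$ with $TM/\R X_\pm$, and let $I_q$ be the projection along $X_\pm$. Thus $E_+$ and $E_-$ agree away from $L$. Orient $L$ by $dy$. Up to an overall sign, the relative Euler class of the two bundles is dual to the cycle $\ell$ that has weight $2(p-1)$ on each component of $L$.

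\section{A nonvanishing Alexander polynomial}\label{Sec-Alexander}

Suppose that a primitive class $\psi$ has nonvanishing Alexander polynomial $\Delta^\psi$. Then the infinite cyclic cover $M_\infty$ satisfies $H_2(M_\infty)\cong\Q$ \cite{Milnor}. A \emph{level} is a connected closed surface in $M_\infty$ that separates the two ends and has least genus among such surfaces. Levels are incompressible. A \emph{slab} is the region between two disjoint levels. The second homology of a slab injects into that of $M_\infty$, so it is spanned by a level.

\begin{proposition}\label{cyclic}
There is a connected finite cover of $M$ with a primitive class $\psi$ such that:
\begin{enumerate}
\item $\Delta^\psi\neq0$, and the dual of $\psi$ maps to zero in $H_2(M)$;
\item $\psi$ is nonzero on every elevation of every component of a wall link;
\item slabs have quasiconvex groups, and $M_\infty$ is exhausted by slabs whose groups are malnormal in $\pi_1M_\infty$.
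\end{enumerate}
\end{proposition}

We first achieve (1) and (2) with a fibered class.

\begin{lemma}\label{null_fiber}
Some connected finite cover $M_1$ of $M$ has a fibered class $\psi_1$ that satisfies (1) and (2).
\end{lemma}

\begin{proof}
Take a quasi-Fuchsian surface $A\to M$ that lifts to an embedding in its own cover and is transverse to the wall links. At each intersection point, attach a high power of the link component. With compatible powers, (F4) shows that the resulting complex generates a quasiconvex free product $H$ of $\pi_1A$ with a free group. Apply (F4) and (F1) to a free product of two conjugates of $H$. We get a finite cover $M'$ containing disjoint embedded lifts $A,A'$ of the surface, such that no elevation of a link component meets both, and $\pi_1M'$ retracts onto $\pi_1A*\pi_1A'$. In particular, $M'\setminus(A\cup A')$ is connected, and $H^1(M')\to H^1(A)\oplus H^1(A')$ is onto.

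Choose closely spaced points $q_j$ around $\mathcal C$, indexed by $\Z/2N$, with $q_{j+N}=-q_j$. On the $j$th of $2N$ copies of $M'$, choose a closed form that is close to $\omega_{q_j}$, equals $\omega_{q_j}$ near $A$, and equals $\omega_{q_{j+1}}$ near $A'$. We choose the corrections to depend linearly on $\omega_{q_{j+1}}-\omega_{q_j}$. Cut copy $j$ along $A'$ and copy $j+1$ along $A$, and reglue them crosswise, for all $j$. This gives a connected cover $M_1$ of $M$ with a closed form. The deck transformation $j\mapsto j+N$ reverses the sign of this form, so its dual maps to zero in $H_2(M;\R)$.

Each elevation of a link component stays in two consecutive copies, so its length is bounded independently of $N$. Away from the corresponding walls, its period is nonzero. Near those walls, we make all periods nonzero by shifting the $q_j$ by a common small multiple of $\sigma$. After a small exact correction, the form is $d\,\mathrm{Re}(z^p)+f\,dy$ near each such elevation, up to sign, with $f$ a nonzero constant. It is then nonsingular everywhere. Perturb its class to a rational class whose dual still maps to zero, and rescale.
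\end{proof}

\begin{lemma}\label{thick}
Some connected finite cover $M_2$ of $M_1$ has a class $\psi$ satisfying (1) and (2), and an acylindrical guts piece $G\to M_2$ on which $\psi$ vanishes, such that $\Pol(G;M')$ is a summand of $\Pol(M')_\psi$ for all connected finite covers $M'$.
\end{lemma}

\begin{proof}
Let $H$ be a free subgroup of rank two in the fiber group of $\psi_1$. Its Kleinian manifold is a genus two handlebody $G$. Choose a separating curve $c\subset\partial G$ far from the disk set in the curve graph \cite{Hempel}, and use it as the suture. An essential annulus missing $c$, or an essential one-holed torus bounded by $c$, would give an essential disk close to $c$ by boundary compression. So $G$ is an acylindrical guts piece.

Take $\Sigma$ from Lemma \ref{necklace}, and let $T$ be $\Sigma$ cut along $c$. In the cyclic cover of the amalgam dual to $c\subset\Sigma$, we find a subgroup $H*_c\pi_1T*_cH$. By Johannson's deformation theorem, its compact core $R$ is obtained by gluing two copies of $G$ to $T\times I$ along their sutures. So $R$ is a taut sutured manifold with two closed boundary components.

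By (F4) and (F1), some finite cover $M_2$ of $M_1$ contains two disjoint lifts $R,R'$ of this core, and $\pi_1M_2$ retracts onto $\pi_1R*\pi_1R'$. Coorient $\partial R$ from one side of $R$ to the other, and coorient $\partial R'$ oppositely. Let $\xi$ be dual to this surface, which is null-homologous in $M_1$. The surface is norm-minimizing in the boundary connected sum of $R$ and $R'$. The Thurston norm is half the Gromov norm \cite{Gabai83}, so the retraction shows that the surface is norm-minimizing in $M_2$. By Theorem \ref{polytopes}, $\Pol(G;M')$ is a summand of $\Pol(M')_\xi$. Since $\psi_1$ vanishes on $G$, it is also a summand of $\Pol(M')_{\xi,\psi_1}$.

For large $k$, this last face is the one selected by $k\xi+\psi_1$. Since $\psi_1$ is fibered, the multivariable Alexander polynomial of $M_2$ has a nonzero specialization to the plane spanned by $\xi$ and $\psi_1$. So it specializes to zero in only finitely many directions of this plane (compare \cite[Section 3]{Liu}). Condition (2) also excludes only finitely many $k$. Take $\psi$ proportional to $k\xi+\psi_1$ with $k$ large.
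\end{proof}

\begin{proof}[Proof of Proposition \ref{cyclic}]
Take $\psi$ from Lemma \ref{thick}. It is not fibered, by Lemma \ref{detection}. So slabs have quasiconvex groups by (F2).

We claim that some level has no essential annulus on its upper side. Suppose that a level $Z$ has one, which we may take to be embedded. The upper boundary of a regular neighborhood of $Z$ and the annulus has the same Euler characteristic as $Z$, and has no spheres. So it consists of a level $Z'$ and possibly a torus that bounds a solid torus. The slab between $Z$ and $Z'$ is not a product, and product annuli cut it into products and solid tori.

If the claim fails, this procedure gives an infinite increasing sequence of pairwise nonisotopic levels. Least area levels have bounded area and diameter, so there are only finitely many levels up to isotopy and deck transformations. Hence two levels in the sequence differ by a nontrivial deck transformation. A finite cyclic cover of $M_2$ is then a union of slabs of the above kind. By Theorem \ref{polytopes}, the faces selected by $\psi$ in all its covers are sums of segments parallel to elevations of the cores. This contradicts Lemmas \ref{detection} and \ref{thick}.

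Likewise, some level has no essential annulus on its lower side. Far apart translates of these two levels bound the required slabs.
\end{proof}

\section{Blocks}\label{Sec-blocks}

Replace $M$ by the cover in Proposition \ref{cyclic}, and pull back all the data of Section \ref{Sec-plane}. By (1), each $E_k$ has zero rational Euler class on $M_\infty$. So it has a flat connection $D_k$ over $M_\infty$ whose holonomies are roots of unity. By (2), each wall link lifts to finitely many lines joining the two ends of $M_\infty$. We call these lines, and their lifts to further covers, \emph{strands}.

Fix a level $Z$ transverse to the strands, and a slab $P$ with malnormal group that contains $Z$ in its interior. Take $P$ so large that $\phi$ and $\sigma$ are independent on it, and that it contains the part of each strand between its first and last intersections with $Z$. Let $t$ be a high positive power of the generating deck transformation. Write $W[i,j]$ for the smallest slab containing $t^iP$ and $t^jP$. A closed geodesic homotopic into $P$ stays within a bounded distance of $P$. So $P$ and $tP$ give a malnormal pair in $\pi_1W[0,1]$.

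A \emph{block} is a compact $3$--manifold immersed in $M_\infty$, with an oriented plane bundle and a flat connection $D$, whose boundary lies in finitely many disjoint \emph{ports}. A port is a connected finite cover of some $t^iP$, which we identify with $P$. It is attached to the rest of the block either along its top, and is then \emph{incoming}, or along its bottom, and is then \emph{outgoing}. Each port has a color $k$, and the bundle over it is $E_k$. Its \emph{state} is the class of the closed form $\theta$ on the port for which $D=D_k|_P-\theta$. Its \emph{seam} is the preimage of $Z$. To \emph{trim} a block is to discard the part of each port beyond the seam.

\begin{lemma}\label{gluing}
Consider finitely many blocks. Suppose that some of their ports are given labels $(k,P',v)$, where $P'$ is a connected finite cover of $P$ and $v\in H^1(P';\R)$. A port with this label has color $k$ and a chosen covering map to $P'$ over $P$, and its state is the pullback of $v$. Suppose that, for each label, the incoming and the outgoing ports have the same total degree over $P$. Then, after passing to finite covers of a common degree, the labeled ports can be identified in pairs, compatibly with the maps to $P'$ and the states.
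\end{lemma}

\begin{proof}
By separability, there is a finite regular cover of $M$ in which an elevation $\hat P$ of $P$ covers every port. Pull all blocks back by this cover. Every port becomes a copy of $\hat P$. Since $\hat P\to P$ is regular, ports with the same label are isomorphic over $P'$. The incoming and outgoing ones are equal in number.
\end{proof}

Connections with equal states agree after a change by an exact form. If all ports are paired, the trimmed blocks glue up to a closed manifold immersed in $M$, that is, to a finite cover.

\subsection*{Junctions}
Let $q\in\mathcal C$ be a rational class of color $k$, and let $n$ be an integer. The slab $W[0,1]$ with the connection $D_k-n\omega_q$ is a block. Its incoming state is $nq$. Its outgoing state is $nq+\gamma_k$, where $\gamma_k\in H^1(P)$ compares $D_k$ with its translate.

Pass to a cover in which all ports are given maps to a fixed cover $P'$ of $P$. Let $\tau\in H^1(P')$, and select any set of ports. Apply Lemma \ref{signs} to each selected port and add the results in a fiber product. We obtain a closed form $\Theta$ whose class is $\pm\tau$ over the selected ports and zero on all others. Subtracting $s\Theta$ from the connection replaces each selected state $v$ by $v+s\tau$ and $v-s\tau$, each with half the degree. We call this a \emph{split} with direction $\tau$ and amplitude $s$.

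Splits can be iterated along any finite binary tree, independently on the incoming and on the outgoing side. The resulting blocks are called \emph{junctions at $q$}. The underlying cover and the forms $\Theta$ depend only on the two trees and the directions. They do not depend on the amplitudes.

\subsection*{Crossings}
Fix a wall $u$, with link $L$ and adjacent colors $\pm$. On a manifold immersed in $M_\infty$, a coloring of the strands of $L$ by $\pm$ defines a plane bundle. It equals $E_\pm$ near the strands of color $\pm$, and equals both away from the strands.

\begin{lemma}\label{crossing}
For each $\tau\in H^1(P)$ there is a block $Y$, whose bundle is defined by a coloring of the strands of $L$, with a flat connection $D^0$ and closed forms $\Theta,\Xi$, such that the following hold.
\begin{enumerate}
\item All strands in a port have the color of the port. In each color, the incoming and outgoing ports have the same total degree. The states of $D^0$, and the classes of $\Xi$ on the ports, are rational.
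\item On each port of color $\pm$, the form $\Theta$ is cohomologous to $\pm\sigma$ or $\pm2\sigma$, and it equals that form near the seam. Near each strand of color $\pm$ in the trimmed block, $\Theta=f(y)dy$ with $\pm f>0$.
\item Push the classes of $\Xi$ on the ports of color $\pm$ forward to $H^1(P)$. Then the outgoing sum minus the incoming sum is $\pm\mu\tau$, for some $\mu>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a coloring with zero Euler class.} Let $W=W[0,j]$ with $j$ large. On each strand, mark a point shortly above its last visit to a neighborhood of $P$, and a point shortly below its first visit to a neighborhood of $t^jP$. Choose slabs $B^-\supset P$ and $B^+\supset t^jP$ at the two ends of $W$, of size independent of $j$. We require them to contain the marked points deep inside, and to contain all parts of the strands in $W$ other than the arcs between the marked points.

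Each strand is at bounded distance from a geodesic line that covers a closed geodesic. Let $K$ consist of $B^-$ and $B^+$, joined by one long segment from each of these lines. Distinct lines are not asymptotic, and they leave every slab. So by (F4), $K$ is $\pi_1$--injective, with quasiconvex group
$$H=\pi_1B^-*\pi_1B^+*F,$$
where $F$ is free. Each component of $L\cap W$ is homotopic into $K$, keeping its parts outside the marked arcs fixed. Thus $\ell\cap W$ defines a class in $H_1(K,\partial W)$. It comes from a class $x\in H_1(K)$, because $\psi(\ell)=0$ by Proposition \ref{cyclic}(1). Strands along the same geodesic have the same direction, as $\sigma$ is positive on $L$. Hence $x$ has nonzero image in $H_1(F)$.

The two components of $\partial W$ are boundary components of a compact core for $H$, and they form a basis of $H_2(H)$. So the core has exactly one further boundary component, and its first homology is carried by its boundary. Therefore, modulo $H_1(\partial W)$, the class $x$ is a rational multiple of a simple closed curve $c$ on that third component.

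Apply Lemma \ref{halving} in a finite cyclic cover of $M$ in which $W$ embeds. Let $Y_0\subset\hat M$ be the preimage of $W$. The partition $K^\pm$ colors the strands and the ports of $Y_0$ compatibly. The Euler class of the resulting bundle is
$$\tfrac12\bigl(e(E_+)+e(E_-)\bigr)\pm\tfrac12\,\mathrm{PD}(\ell^+-\ell^-),$$
where $\ell^\pm$ is the part of the lift of $\ell$ with color $\pm$. The first term vanishes on $W$. The second vanishes by Lemma \ref{halving}(1). So the bundle has a flat connection $D^0$ over $Y_0$ with finite holonomy.

\emph{Step 2: the form $\Xi$.} The slabs $t^{-j}B^+$ and $B^-$ intersect in $P$. The second homology of their union is spanned by a level. By the Mayer--Vietoris sequence, $\tau=\theta^+-\theta^-$ on $P$ for some $\theta^\pm\in H^1(B^\pm)$. Since $c$ is nonzero in $H_1(F)$, these extend to a class on $K$ that vanishes on $c$. Lemma \ref{halving}(2) gives a form $\Xi$ on $Y_0$ satisfying (3). Put $\Theta=0$ on $Y_0$.

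\emph{Step 3: moving off the wall.} Let $P_1$ be an outgoing port of $Y_0$, say of color $+$. On it we have $D^0=D_+-\alpha$ and $\Xi=\beta$, with rational classes $\alpha,\beta$. Take a cover of $W[j,j+1]$ whose incoming ports all cover $P_1$. Give it the color $+$ and the data $(D^0,\Xi,\Theta)=(D_+,0,\sigma)$. Perform three splits on the incoming side. First split the connection by $\alpha$. Where the sign is positive, split $\Xi$ by $\beta$. Where both signs are positive, split $\Theta$ by $\sigma$. The ports with $\Theta=0$ now match $P_1$ in all three data. The other incoming ports have $\Theta=\sigma$ or $2\sigma$, and the outgoing ports are unchanged.

Do this for every outgoing port of $Y_0$, using $-\sigma$ in the color $-$. Do the symmetric construction over $W[-1,0]$ for the incoming ports. Taking suitable numbers of copies, glue all ports with $\Theta=0$ as in Lemma \ref{gluing}. The data on the outermost ports are pulled back from $M_\infty$. So we can prolong the result by covers of $W[-l,-1]$ and $W[j+1,j+l]$ that carry the data $(D_\pm,0,\pm\sigma)$. Call the resulting block $Y$. Splits preserve degrees and averages, so (1) and (3) hold. We may take $\Theta$ equal to $\pm\sigma$ or $\pm2\sigma$ on all ports.

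The seams of $Y$ lie over $t^iZ$ for $i\in\{-l,0,j,j+l\}$. Consider a strand of the trimmed block. If both its ends lie over the same $t^iZ$, then it stays in one port by the choice of $P$, and $\Theta$ has the required sign along it. Otherwise it runs across one of the two prolongations. Indeed, a strand that leaves a port over $P$ does so downward and cannot return to $Z$, and similarly for $t^jP$. The integral of $\Theta$ along such a strand is $\pm$ its $y$--length, up to an error bounded independently of $l$. For large $l$ it has the required sign. Changing $\Theta$ by an exact form supported near these strands, away from the seams, gives (2).
\end{proof}

\section{The virtual Anosov theorem}\label{Sec-proof}

We now prove Theorem \ref{main}. For every large multiple $n$ of a fixed integer, we glue junctions and crossings into a cover to which Proposition \ref{criterion} applies. All choices below are made in the order given, and none of them depends on $n$.

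\subsection*{Geometry of the blocks}
For each wall, take the blocks of Lemma \ref{crossing} as $\tau$ runs through a basis of $H^1(P)$ and its negative. By Lemma \ref{wall}, there are a metric $g$ for each wall and a small rational $\epsilon>0$ such that $(\omega+\epsilon\Theta,g)$ is good on the trimmed blocks, and $(\omega+s\sigma,g)$ is good on $M$ for $0<|s|\leq2\epsilon$. Projection along $X_\pm$ identifies the bundle of each block with $\ker(\omega+\epsilon\Theta)$.

Remove from $\mathcal C$ the classes $u+s\sigma$ with $u$ a wall and $|s|<\epsilon$. This leaves a compact arc $\mathcal C_k$ in each color. There is a continuous family of metrics $g_q$, $q\in\mathcal C_k$, such that $(\omega_q,g_q)$ is good, and $g_q$ is the metric of the wall for $|s|\leq2\epsilon$. Indeed, $\ker\omega_q$ is a taut foliation of a hyperbolic manifold. By Candel's theorem \cite{Candel} and smoothing, any metric is conformal to one with negatively curved leaves. The condition on the logarithm of the conformal factor is open and convex, so a partition of unity in $q$ gives the family.

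Choose a connected regular finite cover $P'$ of $P$ that covers all ports of the crossing blocks. Pass to covers of these blocks whose ports cover $P'$, and use every covering map to $P'$ equally often. Put
$$V=H^1(P';\R),\qquad V_0=H^1(P;\R)\subset V.$$
The arcs $\mathcal C_k$ embed in $V_0$. Let $\mathcal L\subset H^1(P';\Q)$ be a lattice containing all $\gamma_k$ and all states of the connections $D^0$. Choose a basis $\tau_1,\dots,\tau_b$ of $\mathcal L$. From now on, all splits have a direction $\tau_i$ or $\tau_i+\tau_j$. Choose $d_1$ with $2b\,2^{-d_1}\leq4^{-b}/2$, and put $d_0=2b+bd_1$.

For $x$ in a neighborhood of $\mathcal C_k$ in $V$, choose a good pair $(\omega_x,g_x)$ on $P'$ with $[\omega_x]=x$, and an isomorphism $I_x\colon E_k\to\ker\omega_x$. We take these to be continuous in $x$ and to extend the families over $\mathcal C_k$. These are the \emph{standard data} for a seam with state $nx$.

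Consider a junction at $q\in\mathcal C_k$ whose trees have depth at most $d_0$ and whose amplitudes are at most $2\delta n$. Its connection is $D_k-n\upsilon$, where $\upsilon$ is closed. There are only finitely many underlying covers, so $\upsilon\to\omega_q$ uniformly as $\delta\to0$. Fix a small rational $\delta>0$. We can then change $\upsilon$ by a small exact form, and perturb $g_q$ and $I_q$, so that the pair stays good and the following hold near each seam with state $nx$. The connection is $D_k|_P-n\omega_x$, and the metric and the bundle map are the standard ones. On outgoing ports $\upsilon$ differs from $\omega_x$ by $O(1/n)$, and we remove this difference by a cutoff, without changing the connection. A bounded number of further splits with bounded amplitudes changes these data by $O(1/n)$, so such splits are allowed too.

Cover each $\mathcal C_k$ by the interiors of finitely many cubes $Q=q+\delta[-1,1]^b$, with rational centers $q\in\mathcal C_k$. Give each crossing block the connection
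$$D^0-n(\omega+\epsilon\Theta+\epsilon'\Xi),$$
where $\epsilon'>0$ is rational and small. Its states are of the form $nx+v$, where $x$ is a fixed rational point inside a cube and $v\in\mathcal L$ is fixed. Its seams can be made standard in the same way.

Choose $N\geq4/\delta$ such that $\mathcal L/N$ contains these points $x$ and the centers and vertices of the cubes. Let $n=Nm$. The \emph{grid} of color $k$ is the set of points of $m\mathcal L$ in the dilated cubes $nQ$ of that color. After division by $n$, it does not depend on $n$.

All choices are made symmetric under the \emph{mirror} operation. This operation changes the sign of all forms and states and reverses the orientation of the plane bundles. It exchanges opposite colors.

\subsection*{Balancing}
The \emph{boundary} of a block is the signed measure on colored states that counts outgoing ports positively and incoming ports negatively, by degree. We normalize junctions to have degree one. The \emph{moment} of a measure in a given color is its first moment divided by $n$. Each of our blocks has boundary of mass zero and moment in $V_0$, in each color. A junction has moment $\gamma_k/n$. A \emph{combination} of blocks has nonnegative rational coefficients. We write $[v]$ for the unit mass at $v$.

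We use two kinds of trees inside a cube $nQ$, with coordinates measured from its center.

To \emph{round} a state in the $i$th coordinate, split it in the direction $\tau_i$ with amplitude equal to the distance from that coordinate to $m\Z$. Both new states lie in the same cell of the grid, and one has $i$th coordinate in $m\Z$. After $d$ roundings in each coordinate, at most a fraction $b2^{-d}$ of the mass is off the grid.

To \emph{steer} from $nq$ or $nq+\gamma_k$ to a state $v\in\mathcal L\cap nQ$, treat the coordinates in turn, with two splits for each. The first split has one branch whose $i$th coordinate is a multiple of $m$ nearest to $v_i/2$. The second is applied to that branch, and has one branch whose $i$th coordinate is $v_i$. One leaf of this tree is $v$, with mass $4^{-b}$. For large $n$, all leaves lie in $\mathcal L\cap nQ$.

\begin{lemma}\label{rounding}
For large $n$, every $v\in\mathcal L\cap nQ$ and either sign, there is a combination of junctions, of total weight at most $2\cdot4^b$, whose boundary is $\pm[v]$ plus a measure on the grid.
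\end{lemma}

\begin{proof}
Take a junction at the center of $Q$. Steer to $v$ on the outgoing or the incoming side, according to the sign. Round all other leaves on both sides $d_1$ times in each coordinate. With weight $4^b$, this junction has boundary $\pm[v]$, plus a grid measure, plus an error in $\mathcal L\cap nQ$ of total variation at most $1/2$. Cancel the error by junctions of the same kind, and continue. The weights sum to a geometric series. There are only finitely many signed states, so the sum is obtained by inverting a rational matrix, and it is a finite rational combination.
\end{proof}

\begin{lemma}\label{balance}
For infinitely many $n$, some nonzero combination of junctions and crossing blocks has boundary zero. The junctions used have depth bounded independently of $n$, and their splits beyond depth $d_0$ have bounded amplitudes.
\end{lemma}

\begin{proof}
Identify each colored state with its mirror image. It suffices to find a combination with zero boundary after this identification, since we can then add its mirror image. There are now $r$ colors. Let $\mathcal E$ be the finite-dimensional space of grid measures that have mass zero and moment in $V_0$, in each color. Let $\mathcal E_0$ be the subspace where all moments vanish.

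The space $\mathcal E_0$ is spanned by the second differences
$$\Delta=[v+m\tau]+[v-m\tau]-2[v],$$
where $\tau$ is one of our directions and the three grid points lie in one cube. Indeed, a function that annihilates them is affine on each cube. The interiors of the cubes of one color have connected union, so the function is affine on the whole grid of that color.

Given such a $\Delta$, take a junction at the center of its cube, and steer to $v$ on both sides. Corresponding leaves on the two sides are a bounded distance apart, and the incoming ones lie on the grid. On one side, split the leaf $v$ into $v\pm m\tau$. Round the outgoing leaves $d$ times in each coordinate. For fixed $d$, these roundings have bounded amplitudes. Cancel what remains off the grid by Lemma \ref{rounding}. The boundary of the resulting combination lies in $\mathcal E$. It equals $\pm4^{-b}\Delta/2$ up to an error of size $O(2^{-d})$, uniformly in large $n$, and its moments are $O(1/n)$. Fix $d$ large, and let $n\to\infty$ along a subsequence on which these boundaries converge. The limits lie in $\mathcal E_0$ and are close to the vectors $\pm4^{-b}\Delta/2$. So they positively span $\mathcal E_0$.

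Next, take each crossing block and cancel its states off the grid by Lemma \ref{rounding}. The resulting boundaries lie in a bounded subset of $\mathcal E$, and we may assume that they converge. By Lemma \ref{crossing}(3), the limit moments at the wall between the colors $k$ and $k+1$ are positive multiples of
$$-\tau\text{ in color }k,\qquad \tau\text{ in color }k+1.$$
Here the form $\omega+\epsilon\Theta$ contributes nothing, because splits preserve averages. The color $r+1$ is the mirror image of the color $1$. So the last wall gives $-\tau$ in color $r$ and $-\tau$ in color $1$. As $\tau$ runs through a basis and its negative, these vectors positively span $V_0^r$.

Thus the limits together positively span $\mathcal E$. This is an open condition on a finite family of vectors in $\mathcal E$, so it holds for all large $n$ in the subsequence. A positively spanning family of rational vectors satisfies a linear relation with positive rational coefficients.
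\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clear denominators in Lemma \ref{balance}, and apply Lemma \ref{gluing}. The trimmed blocks glue up to a finite cover of $M$. Let $M_n$ be a component. The standard data agree along the seams. So $M_n$ has a metric $g_n$, a nonsingular $1$--form $u_n$, and a plane bundle with a flat connection $D_n$. After orthogonal projection and normalization, the bundle maps give an isometry from this bundle to $\ker u_n$.

On each block, these data are pulled back from one of finitely many compact manifolds. There $(u_n,g_n)$ is within $O(1/n)$ of a compact family of good pairs, and the bundle maps are bounded in $C^\infty$. The connection $D_n$ equals a fixed connection minus $nu_n$, up to a bounded term. Hence $\nabla_n=D_n+a_nJ$ with $a_n-2\pi nu_n$ uniformly bounded in $C^\infty$. By Proposition \ref{criterion}, for large $n$, a finite cover of $M_n$ has a contact form with Anosov Reeb flow. It is a finite cover of the manifold that we started with.
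\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AGM} I.~Agol, D.~Groves and J.~F.~Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi \textbf{4} (2016), e1.

\bibitem{AZ} I.~Agol and Y.~Zhang, \emph{Guts in sutured decompositions and the Thurston norm}, arXiv:2203.12095.

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3--manifold groups}, European Mathematical Society, 2015.

\bibitem{BC} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3--manifolds}, J. Topol. \textbf{1} (2008), 603--642.

\bibitem{Barbot} T.~Barbot, \emph{Plane affine geometry and Anosov flows}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 871--889.

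\bibitem{BST} T.~Barthelm\'e, F.~Salmoiraghi and C.~C.~Tsang, \emph{There is only one transitive Anosov flow (in dimension 3, with orientable foliations, up to bicontact padding and Goodman surgeries)}, arXiv:2611.00977.

\bibitem{BBMY} F.~B\'eguin, C.~Bonatti, B.~Ma and B.~Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3--manifolds}, arXiv:2603.06105.

\bibitem{Candel} A.~Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 489--516.

\bibitem{Duan} J.~Duan, \emph{Universal $L^2$--torsion and sutured decomposition for 3--manifolds}, arXiv:2512.01305.

\bibitem{FH} P.~Foulon and B.~Hasselblatt, \emph{Contact Anosov flows on hyperbolic 3--manifolds}, Geom. Topol. \textbf{17} (2013), 1225--1252.

\bibitem{FHS} M.~Freedman, J.~Hass and P.~Scott, \emph{Least area incompressible surfaces in 3--manifolds}, Invent. Math. \textbf{71} (1983), 609--642.

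\bibitem{FL} S.~Friedl and W.~L\"uck, \emph{Universal $L^2$--torsion, polytopes and applications to 3--manifolds}, Proc. Lond. Math. Soc. \textbf{114} (2017), 1114--1151.

\bibitem{Gabai83} D.~Gabai, \emph{Foliations and the topology of 3--manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem{Gabai87} D.~Gabai, \emph{Foliations and the topology of 3--manifolds. II}, J. Differential Geom. \textbf{26} (1987), 461--478.

\bibitem{Gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999), 65--72.

\bibitem{Goodman} S.~Goodman, \emph{Dehn surgery on Anosov flows}, Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983, 300--307.

\bibitem{Hempel} J.~Hempel, \emph{3--manifolds as viewed from the curve complex}, Topology \textbf{40} (2001), 631--657.

\bibitem{Herrmann} G.~Herrmann, \emph{Sutured manifolds and $L^2$--Betti numbers}, arXiv:1804.09519.

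\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

\bibitem{Kielak} D.~Kielak, \emph{The Bieri--Neumann--Strebel invariants via Newton polytopes}, Invent. Math. \textbf{219} (2020), 1009--1068.

\bibitem{Liu} Y.~Liu, \emph{A criterion for virtual Euler class one}, arXiv:2411.11492.

\bibitem{Milnor} J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem{Mitsumatsu} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier \textbf{45} (1995), 1407--1421.

\bibitem{Osin} D.~Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. \textbf{167} (2007), 295--326.

\bibitem{Potrie} R.~Potrie, \emph{Robust dynamics, invariant structures and topological classification}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

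\bibitem{Thurston} W.~P.~Thurston, \emph{Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\bibitem{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\bibitem{Wojtkowski} M.~P.~Wojtkowski, \emph{Magnetic flows and Gaussian thermostats on manifolds of negative curvature}, Fund. Math. \textbf{163} (2000), 177--191.

\bibitem{Yazdi} M.~Yazdi, \emph{On Thurston's Euler class-one conjecture}, Acta Math. \textbf{225} (2020), 313--368.

\end{thebibliography}

\end{document}
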